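# Topological embeddability of 3-manifolds in ℝ⁴ is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is no algorithm that decides whether a triangulated closed orientable 3-manifold embeds topologically in ℝ⁴. The same holds for locally flat embeddings, and for hyperbolic 3-manifolds with fixed torsion-free homology.

## 1. Introduction

The question of which closed 3-manifolds embed in $\mathbb R^4$, or equivalently in $S^4$, goes back to Hantzsche [Ha]. In the topological category every integral homology sphere embeds [F82]. There are obstructions from linking forms and signatures [Ha, GL], and the answer is known for some geometric families [CH]. Hillman's monograph surveys the subject and judges it unlikely that the question will ever be reduced to familiar invariants [Hi, Preface].

The best previous results on the algorithmic problem are these.

* Embeddability of finite complexes in $\mathbb R^3$ is decidable, by Matoušek, Sedgwick, Tancer and Wagner [MSTW].
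* For $d\ge5$, PL embeddability of $(d-1)$- and $d$-complexes in $\mathbb R^d$ is undecidable, by Matoušek, Tancer and Wagner [MTW]. The proof uses Novikov's theorem that $S^d$ is unrecognizable for $d\geq 5$.
* In $\mathbb R^4$ the problem for complexes is NP-hard [MTW].

To my knowledge, no undecidability result was known for embeddings in $\mathbb R^4$, in any category, for either manifolds or complexes.

**Theorem A.** *There is no algorithm that decides whether a given triangulated closed orientable 3-manifold embeds topologically in $\mathbb R^4$. This remains true if embeddings are required to be locally flat. It also remains true if, for a suitable fixed $n$, the input is restricted to hyperbolic manifolds with $H_1\cong\mathbb Z^{2n}$.*

In particular, topological embeddability of finite 3-dimensional complexes in $\mathbb R^4$ is undecidable. Our embeddings come from Freedman's theory, so we do not settle the smooth or PL problem (Kirby's Problem 3.20; see [BB]).

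For $i=0,1$, let $S_i$ be the set of $m\in\mathbb N$ such that the $m$-th Turing machine halts on input $m$ with output $i$. These sets are *recursively inseparable*: no decidable set contains $S_0$ and misses $S_1$. Theorem A therefore follows from the next statement.

**Theorem B.** *There are an integer $n$ and a computable sequence of triangulated closed orientable hyperbolic 3-manifolds $M_m$, with $H_1(M_m)\cong\mathbb Z^{2n}$, such that:*

1. *if $m\in S_0$, then $M_m$ has a locally flat embedding in $S^4$;*
2. *if $m\in S_1$, then $M_m$ has no topological embedding in any $\mathbb Z/2$-homology 4-sphere.*

### The idea and its sources

Kalfagianni and Lin [KL] study a Seifert surface by pushing a half basis of curves into its complement and reading them in nilpotent quotients of the complement's group. They realize commutator words geometrically, and exploit the fact that a commutator becomes trivial when either entry is deleted [KL, Lemma 2.10].

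We use this last fact in a similar setting one dimension higher. We build a hypersurface $M\subset S^4$ with two half bases $\{x_i\}$ and $\{y_j\}$. The $y_j$ die on one side, whose group $G$ has a hard word problem, and the $x_i$ die on the other. Each commutator $[x_i,y_j]$ therefore dies on both sides.

We then tie a knot of large signature into $M$ along these commutators and along a test word $w(x)$. If $w=1$ in $G$, the new manifold still embeds. Conversely, the commutators force *every* embedding of the new manifold to have a side with the same finite 2-group quotients as $G$, and $w$ must die in all of them.

Several other known ideas are used. The initial embedding is a construction of Gilmer–Livingston [GL] and Lickorish [Li]. Section 4 adapts the method of Cochran–Friedl–Teichner [CFT]. Playing large signatures against the Cheeger–Gromov bound is due to Cochran–Teichner [CT], building on [COT].

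## 2. Group theory

### 2.1. An inseparable word problem

Results of the following kind go back to Gurevich [Gu] and Kharlampovich [Kh]. We prove the exact form we need.

**Proposition 1.** *There are a finite presentation $H=\langle x_1,\dots,x_a\mid u_1,\dots,u_b\rangle$ and a computable sequence of words $w_m$, with all $u_j$ and $w_m$ in the commutator subgroup of the free group, such that:*

* *if $m\in S_0$, then $w_m=1$ in $H$;*
* *if $m\in S_1$, then $w_m$ has nontrivial image in some finite 2-group quotient of $H$.*

*Proof. Step 1: a ring.* Fix a deterministic Turing machine with a one-way infinite tape and halting states $q_0,q_1$, which on input $m$ halts in state $q_i$ exactly when $m\in S_i$.

Write configurations as words $\alpha q\beta\#$, where $\alpha,\beta$ are tape words, $q$ is a state, and $\#$ is an end marker. The machine is described by finitely many rules $\ell\to\ell'$ of the forms
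$$qs\to s'q',\qquad tqs\to q'ts',\qquad q\#\to q\square\#.$$
Here $s,s',t$ are tape letters, $\square$ is the blank, and $q$ is not a halting state. At most one rule applies to any configuration. Applying a rule forwards or backwards to a configuration gives a configuration. Let $c_m$ be the initial configuration for input $m$.

Let $\Lambda$ be the unital $\mathbb F_2$-algebra generated by all these letters and one more letter $\tau$, with relations
$$\tau\text{ commutes with every letter},\qquad \ell=\tau\ell'\text{ for every rule},\qquad q_0=0.$$
This is a finitely presented ring. Let $I$ be the ideal generated by the letters, including $\tau$. Then $\Lambda/I=\mathbb F_2$, and every $\Lambda/I^k$ is finite.

If $m\in S_0$, following the computation shows that $c_m=0$ in $\Lambda$.

Suppose $m\in S_1$, so that $c_m$ reaches a configuration $h$ in state $q_1$ after $T$ rule applications. Let $\Omega$ be the set of words with the following property: if the word contains $j$ letters $\tau$, then deleting them leaves a configuration that reaches $h$ in exactly $T-j\ge0$ steps.

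The set $\Omega$ is finite, since each configuration has finitely many predecessors. It contains $c_m$, and none of its words contains $q_0$. It is closed under moving $\tau$ and under replacing $\tau\ell'$ by $\ell$. By determinism, it is also closed under replacing $\ell$ by $\tau\ell'$.

The indicator function of $\Omega$ therefore induces a linear map $\Lambda\to\mathbb F_2$. This map takes the value $1$ on $c_m$ and vanishes on $I^k$ for large $k$. Hence $c_m\ne0$ in some $\Lambda/I^k$.

*Step 2: a group.* The Steinberg group $\mathrm{St}_5(\Lambda)$ is finitely presented, since $\mathrm{St}_k$ of a finitely presented ring is finitely presented for $k\ge4$ [KM, Theorem 3]. Write $e_{ij}(z)$ for its standard generators, which map to the elementary matrices. Let
$$\Gamma=\ker\big(\mathrm{St}_5(\Lambda)\to \mathrm{GL}_5(\Lambda/I)\big).$$
This subgroup has finite index, so it has a finite presentation $\langle x_1,\dots,x_{a-1}\mid v_1,\dots,v_l\rangle$.

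Put $g_m=e_{12}(c_m)$. The relations $e_{ik}(zz')=[e_{ij}(z),e_{jk}(z')]$, for distinct $i,j,k$, express $g_m$ effectively in terms of the finitely many elements $e_{ij}(\text{letter})\in\Gamma$. Thus $g_m$ is a computable word in the $x_i$.

If $m\in S_0$, then $g_m=1$. If $m\in S_1$, then $g_m$ has nontrivial image in some $\mathrm{GL}_5(\Lambda/I^k)$. The image of $\Gamma$ there lies in the finite 2-group $1+\mathrm{Mat}_5(I/I^k)$.

*Step 3: commutator form.* Set
$$H=\langle x_1,\dots,x_a\mid [v_j,x_i]\ \ (j\le l,\ i\le a)\rangle,\qquad w_m=[g_m,x_a].$$
If $g_m=1$ in $\Gamma$, then $g_m$ is central in $H$, so $w_m=1$.

Suppose instead that $\theta\colon\Gamma\to P$ is a homomorphism to a finite 2-group with $\theta(g_m)\neq1$. Map $H$ to $(P\times P)\rtimes\mathbb Z/2$ by sending $x_i$ to $(\theta(x_i),1)$ for $i<a$, and $x_a$ to the involution exchanging the factors. Then $w_m$ maps to $(\theta(g_m),\theta(g_m)^{-1})\ne1$. ∎

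### 2.2. Pro-2 groups

All cohomology has coefficients in $\mathbb F_2$, and is continuous for pro-2 groups. Write $\widehat\pi$ for the pro-2 completion of a group $\pi$. For a finitely generated pro-2 group $Q$, put
$$d(Q)=\dim H^1(Q),\qquad r(Q)=\dim H^2(Q).$$
These are the minimal numbers of generators and relations. We use three standard facts (see [Se, Chapter I]).

* **(P1)** If $Z$ is a compact connected manifold with fundamental group $\pi$, then $H^1(\widehat\pi)=H^1(Z)$, and the natural maps $H^2(\widehat\pi)\to H^2(\pi)\to H^2(Z)$ are injective.
* **(P2)** A homomorphism of pro-2 groups that is injective on $H^1$ is onto. If it is bijective on $H^1$ and injective on $H^2$, it is an isomorphism. This is the pro-2 form of Stallings' theorem.
* **(P3)** If $r(Q)<\infty$ and $U\le Q$ is open of index $k$, then $d(U)-r(U)\ge1+k\,(d(Q)-r(Q)-1)$. This follows from the Reidemeister–Schreier presentation.

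The first half of the next proof is related to results in [HS].

**Lemma 2.** *Let $Q$ be a finitely generated pro-2 group with $d(Q)\ge r(Q)+2$. If $Q$ is generated by closed subgroups $A$ and $B$ that commute elementwise, then $A=1$ or $B=1$.*

*Proof.* We first show that $Q$ has trivial centre. Suppose $z\ne1$ is central. Choose an open normal subgroup $V$ not containing $z$, and put $U=\langle z\rangle V$. Since $U/V$ is a nontrivial cyclic 2-group generated by $z$, there is $\alpha\in H^1(U)$ with $\alpha(z)=1$.

Let $\beta\in H^1(U)$ be nonzero with $\beta(z)=0$, and choose $g\in U$ with $\beta(g)=1$. Under the map $\mathbb Z^2\to U$ given by $z$ and $g$, the class $\alpha\cup\beta$ pulls back to the generator of $H^2(\mathbb Z^2)$.

Thus cup product with $\alpha$ is injective on a hyperplane of $H^1(U)$, and $r(U)\ge d(U)-1$. But (P3) gives $d(U)-r(U)\ge2$, a contradiction.

Now $A\cap B$ is central, hence trivial, so $Q=A\times B$. If both factors were nontrivial, the Künneth formula would give
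$$r(Q)\ge d(A)d(B)\ge d(A)+d(B)-1=d(Q)-1,$$
contrary to the hypothesis. ∎

## 3. The construction

### 3.1. A hypersurface with two half bases

Take $H$ from Proposition 1. Put $n=a+b+2$ and
$$G=\langle x_1,\dots,x_n\mid u_1,\dots,u_b\rangle .$$
This is the free product of $H$ with a free group, and $d(\widehat G)=n$.

Start with an $a$-component unlink in $S^3$, with meridians $x_1,\dots,x_a$ freely generating its group. In its complement choose $b$ disjoint knots representing the conjugacy classes of $u_1,\dots,u_b$. Crossing changes among these $b$ knots preserve those classes, so we may arrange that they also form an unlink. Call the resulting $(a+b)$-component link $L_0$.

Add split unknots to each of the two unlinks until each has $n$ components. We obtain a link $L=L_x\cup L_y$, where $L_x$ and $L_y$ are unlinks with based meridians $x_1,\dots,x_n$ and $y_1,\dots,y_n$. All linking numbers vanish, because the $u_j$ lie in the commutator subgroup.

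Let $M$ be the result of 0-surgery on $L$, and let $\Pi=\widehat{\pi_1M}$. The $x_i$ and $y_j$ form a basis of $H_1(M)=\mathbb Z^{2n}$, so they generate $\Pi$ topologically.

The group $\pi_1M$ is the free product of a free group with the fundamental group of the 0-surgery on $L_0$. That 0-surgery has $\dim H^2=a+b$. By (P1),
$$d(\Pi)=2n,\qquad r(\Pi)\le n-2. \tag{1}$$

Killing the $y_j$ in the group of $L$ leaves the free group of $L_x$. There the longitudes of $L$ are trivial or conjugate to the $u_j$. Hence
$$\pi_1M/\langle\!\langle y_1,\dots,y_n\rangle\!\rangle=G. \tag{2}$$

To embed $M$, write $S^4=D_+\cup_{S^3}D_-$. Let $U_+\subset D_+$ and $U_-\subset D_-$ be tubular neighbourhoods of standard discs bounded by $L_x$ and $L_y$ respectively. The manifolds
$$X=\overline{D_+\setminus U_+}\cup U_-,\qquad Y=\overline{D_-\setminus U_-}\cup U_+$$
have union $S^4$ and common boundary $M$.

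The manifold $X$ has a Kirby diagram with $L_x$ dotted and $L_y$ 0-framed. So $\pi_1M\to\pi_1X$ is the quotient map (2). Symmetrically, every $x_i$ dies in $\pi_1Y$.

### 3.2. Infection

Let $\eta$ be a null-homologous knot in a closed oriented 3-manifold $Z$. Its *preferred longitude* $\lambda_\eta$ is the one that is null-homologous in $Z\setminus\eta$. Let $J\subset S^3$ be a knot with exterior $E_J$. The *infection of $Z$ along $\eta$ by $J$* is
$$Z(\eta,J)=(Z\setminus\operatorname{int}\nu\eta)\cup E_J.$$
The meridian of $J$ is glued to $\lambda_\eta$, and the longitude of $J$ to a meridian of $\eta$, compatibly with the orientations of the two pieces.

There is a standard homology equivalence $E_J\to\nu\eta$ extending the gluing map. It gives a *collapse map* $f\colon Z(\eta,J)\to Z$. By van Kampen's theorem, $f_*$ is onto, and its kernel is normally generated by the commutator subgroup of $\pi_1E_J$. A finite 2-group with cyclic abelianization is cyclic. Therefore
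$$f\text{ induces an isomorphism of pro-2 completions of fundamental groups.} \tag{3}$$

The map $f$ is a homology equivalence, and remains one after deleting another knot disjoint from $\nu\eta$. So it preserves null-homologous knots and their preferred longitudes. We may thus infect along the components of a link either simultaneously or one at a time.

### 3.3. Signature defects and the choice of $J$

Let $Z$ be a closed oriented 3-manifold, and let $\phi\colon\pi_1Z\to P$ be a homomorphism to a finite group. Some number $k\geq1$ of copies of $(Z,\phi)$ bound a compact oriented 4-manifold $W$ over $P$. With $\widetilde W$ the induced $|P|$-sheeted cover, set
$$\rho(Z,\phi)=\frac1k\left(\frac{\operatorname{sign}\widetilde W}{|P|}-\operatorname{sign}W\right).$$
This is the Cheeger–Gromov invariant for a finite group. We use three known facts.

* **(R1)** The value does not depend on $k$ or $W$, and $W$ may be a topological manifold [Ch, §2].
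* **(R2)** There is a constant $C_Z$ with $|\rho(Z,\phi)|\le C_Z$ for all $P$ and $\phi$ [CG; Ch, Theorem 1.1].
* **(R3)** Let $S^3_0(J)$ be the 0-surgery on $J$. Suppose $\phi$ has cyclic image and sends the meridian to an element of order $e$. Then $\rho(S^3_0(J),\phi)=\frac1e\sum_{\omega^e=1}\sigma_J(\omega)$, where $\sigma_J$ is the Levine–Tristram signature (see [CO, §8]).

For the trefoil of suitable handedness, $\sigma(e^{i\theta})$ is $0$ when $|\theta|<\pi/3$ and $2$ when $\pi/3<|\theta|\le\pi$. Fix an integer
$$s>C_M+4n,$$
and let $J$ be the connected sum of $s$ such trefoils.

If $e\ge2$ is a power of $2$, at least half of the $e$-th roots of unity have nonpositive real part, and none has argument $\pm\pi/3$. So for every homomorphism $\phi$ from $\pi_1S_0^3(J)$ to a finite 2-group,
$$\rho(S^3_0(J),\phi)=0\ \text{ if $\phi$ is trivial},\qquad \rho(S^3_0(J),\phi)\ge s\ \text{ otherwise}. \tag{4}$$

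### 3.4. The manifold $M(w)$

Let $w$ be a word in $x_1,\dots,x_a$ lying in the commutator subgroup of the free group. In $S^3\setminus L$ choose a link $\mathcal E$ with $n^2+1$ components:

* for each $i,j\le n$, a knot $\eta_{ij}$ representing $[x_i,y_j]$;
* a knot $\eta_w$ representing $w$.

Each component has linking number zero with each component of $L$. It is therefore null-homologous in $M$, and its preferred longitude is its usual longitude in $S^3$.

Define $M(w)$ to be the infection of $M$ by $J$ along every component of $\mathcal E$. Then $H_1(M(w))\cong\mathbb Z^{2n}$.

A triangulation of $M(w)$ is computable from $w$. The data $L$, $J$, $\eta_{ij}$ and polygonal loops representing the $x_i$ are fixed once and for all. To obtain $\eta_w$, concatenate those loops and perturb to general position. Then triangulate the link exterior and perform the specified gluings.

## 4. If $w=1$, then $M(w)$ embeds

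We need the following theorem of Freedman [F85]. See also [CKP, §1], where a more general theorem is proved.

> An untwisted Whitehead double, with any clasp signs, of a boundary link is *freely slice*. That is, it bounds disjoint locally flat discs in $D^4$ whose complement has fundamental group freely generated by meridians.

**Lemma 3.** *Let $W$ be a compact connected oriented topological 4-manifold with connected boundary $Z$ and zero intersection form. Let $\eta\subset Z$ be a knot that is null-homologous in $Z$ and null-homotopic in $W$. Then $Z(\eta,J)$ bounds a compact oriented topological 4-manifold $W'$ such that $\chi(W')=\chi(W)$. Moreover there is an isomorphism $\pi_1W'\cong\pi_1W$ identifying the map induced by inclusion of the boundary with*
$$\pi_1Z(\eta,J)\xrightarrow{f_*}\pi_1Z\longrightarrow\pi_1W.$$

*Proof. Step 1: a neighbourhood of a disc.* The complement of an interior point of $W$ is smoothable [FQ, §8.2]. In it, $\eta$ bounds a smooth properly immersed disc with $k$ transverse double points. Adding a kink if necessary, assume $k\ge1$. Let $N$ be a regular neighbourhood of the disc, with $N\cap Z=\nu\eta$.

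The manifold $N$ is a kinky handle, and has the following standard description [F82, §2; GS, §6.1]. We have $N\cong\natural^kS^1\times D^3$. In a Kirby diagram, $\eta$ is an unknot in $S^3$, and the dotted link $C$ is an untwisted Whitehead double of $k$ parallel meridians of $\eta$. The boundary $\partial N$ is the 0-surgery on $C$. The 0-framing of $\eta$ in the diagram is its preferred framing in $\partial N$.

*Step 2: the framings agree.* Choose Seifert surfaces for $\eta$ in $\partial N$ and in $Z$. Push the interior of the first into $N$, and the interior of the second into an external collar of $W$. Their union is a closed oriented surface. Its self-intersection number is, up to sign, the difference between the preferred framings of $\eta$ in $\partial N$ and in $Z$. The intersection form of $W$ vanishes, so these framings agree.

*Step 3: replacing $N$.* Infection along $\eta$ ties the solid torus $S^3\setminus\operatorname{int}\nu\eta$ into the knot $J$, without twisting. Hence $(\partial N)(\eta,J)$ is the 0-surgery on an untwisted Whitehead double of $k$ zero-framed parallel copies of $J$.

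Those parallel copies bound parallel Seifert surfaces, so they form a boundary link. Let $N'$ be the exterior of the slice discs given by Freedman's theorem. Then
$$\partial N'=(\partial N)(\eta,J),\qquad \chi(N')=1-k=\chi(N),$$
and $\pi_1\partial N'$ maps onto the free group $\pi_1N'$ of rank $k$.

The image of $\pi_1E_J$ in $\pi_1N'$ is a free group with cyclic abelianization, so it is cyclic. Thus $\pi_1\partial N'\to\pi_1N'$ factors through the collapse map and induces a surjection
$$\pi_1N=\pi_1\partial N\longrightarrow\pi_1N'. \tag{5}$$
Both groups are free of rank $k$, so (5) is an isomorphism.

Now put
$$W'=\overline{W\setminus N}\ \cup\ N',$$
glued along the connected 3-manifold $\partial N\setminus\operatorname{int}\nu\eta$. By Step 2, $\partial W'=Z(\eta,J)$. Also $\chi(W')=\chi(W)$.

The isomorphism (5) commutes with the maps from the fundamental group of the gluing region. Van Kampen's theorem therefore gives $\pi_1W'\cong\pi_1W$. The stated description of the boundary map holds on $\pi_1(Z\setminus\operatorname{int}\nu\eta)$ and on $\pi_1E_J$, and these generate $\pi_1Z(\eta,J)$. ∎

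**Proposition 4.** *If $w=1$ in $H$, then $M(w)$ has a locally flat embedding in $S^4$.*

*Proof.* Every component of $\mathcal E$ is null-homotopic in both $X$ and $Y$. Indeed, the $y_j$ and $w$ die in $\pi_1X=G$, and the $x_i$ die in $\pi_1Y$. Both $X$ and $Y$ have zero intersection form, since they lie in $S^4$.

Take one component $\eta$ of $\mathcal E$. Apply Lemma 3 to both sides, and form the closed manifold
$$\Sigma=X'\cup_{M(\eta,J)}Y'.$$
Since $f_*$ is onto, van Kampen's theorem identifies $\pi_1\Sigma$ with the pushout of $\pi_1X\leftarrow\pi_1M\to\pi_1Y$. This pushout is $\pi_1S^4=1$. Also $\chi(\Sigma)=\chi(X)+\chi(Y)=2$.

So $\Sigma$ is a homotopy 4-sphere, and is homeomorphic to $S^4$ by [F82]. It contains $M(\eta,J)$ as a bicollared submanifold.

By the last assertion of Lemma 3, the remaining components of $\mathcal E$ are null-homotopic in both $X'$ and $Y'$. We can therefore repeat the argument for each of them in turn. ∎

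## 5. If $M(w)$ embeds, then $w$ dies in all finite 2-groups

**Proposition 5.** *If $M(w)$ embeds topologically in a $\mathbb Z/2$-homology 4-sphere, then $w$ has trivial image in every finite 2-group quotient of $H$.*

*Proof.* Write $M'=M(w)$. Every topological embedding of a 3-manifold in a 4-manifold can be approximated by locally flat embeddings, by Ancel's theorem [An]. So assume the embedding is locally flat. Then $M'$ separates the homology sphere into compact connected orientable topological 4-manifolds $X_1$ and $X_2$, each with boundary $M'$.

Put $Q_k=\widehat{\pi_1X_k}$, and identify $\widehat{\pi_1M'}$ with $\Pi$ using (3).

*Step 1: homological constraints.* The Mayer–Vietoris sequence gives
$$H^i(X_1)\oplus H^i(X_2)\cong H^i(M')\cong\mathbb F_2^{2n}\qquad(i=1,2). \tag{6}$$
By (P1) and (P2), each map $\Pi\to Q_k$ is onto, and
$$H^1(Q_1)\oplus H^1(Q_2)=H^1(\Pi). \tag{7}$$

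The composite $H^2(Q_k)\to H^2(X_k)\to H^2(M')$ is injective, and it factors through $H^2(\Pi)$. Together with (1), this gives
$$H^2(Q_k)\hookrightarrow H^2(\Pi),\qquad r(Q_k)\le n-2. \tag{8}$$

*Step 2: every component of $\mathcal E$ dies in $Q_1$ and $Q_2$.* Fix $k$ and a homomorphism from $\pi_1X_k$ to a finite 2-group $P$. By (3), its restriction to $\pi_1M'$ is $\phi f_*$ for some $\phi\colon\pi_1M\to P$. Let $\widetilde X_k$ be the induced cover.

The module $\mathbb F_2[P]$ has a composition series with $|P|$ factors, all equal to the trivial module $\mathbb F_2$. The long exact sequences in homology and (6) give
$$\dim H_2(\widetilde X_k;\mathbb Q)\le\dim H_2(X_k;\mathbb F_2[P])\le|P|\dim H_2(X_k;\mathbb F_2)\le2n|P|.$$
Similarly $\dim H_2(X_k;\mathbb Q)\le 2n$. Computing $\rho$ with $X_k$, as (R1) permits, we obtain
$$|\rho(M',\phi f_*)|\le4n. \tag{9}$$

For $\eta\in\mathcal E$, let $\phi_\eta\colon\pi_1S^3_0(J)\to P$ be the homomorphism with cyclic image sending the meridian to $\phi(\eta)$. Then
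$$\rho(M',\phi f_*)=\rho(M,\phi)+\sum_{\eta\in\mathcal E}\rho(S^3_0(J),\phi_\eta). \tag{10}$$

This is the usual infection formula (compare [COT]), and we recall its proof. For each $\eta$, attach a copy of $S^3_0(J)\times[0,1]$ to $M\times[0,1]$ by identifying the surgery solid torus at level $1$ with $\nu\eta\times\{1\}$. The result is a cobordism $V$ over $P$ from $M\sqcup\bigsqcup_\eta S^3_0(J)$ to $M'$.

In the induced cover $\widetilde V$, each component lying over a copy of $S^3_0(J)$ contains exactly one lifted solid torus. Its core has infinite order in the first homology of that component, since it projects to a nonzero multiple of the meridian. By Mayer–Vietoris, $H_2(\widetilde V;\mathbb Q)$ is carried by $\partial\widetilde V$. So $\operatorname{sign}\widetilde V=0$, and likewise $\operatorname{sign}V=0$. This proves (10).

If $\phi(\eta)\ne1$ for some $\eta\in\mathcal E$, then (4), (10) and (R2) give
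$$\rho(M',\phi f_*)\ge s-C_M>4n,$$
contradicting (9). Since the homomorphism to $P$ was arbitrary,
$$[x_i,y_j]=1\ \text{ for all }i,j,\qquad w=1\qquad\text{in both }Q_1\text{ and }Q_2. \tag{11}$$

*Step 3: one side kills all the $y_j$.* Let $A_k$ and $B_k$ be the closed subgroups of $Q_k$ generated by the images of the $x_i$ and of the $y_j$ respectively. Together they generate $Q_k$, and they commute by (11).

By (7), $d(Q_1)+d(Q_2)=2n$. Number the sides so that $d(Q_1)\ge n$. By (8), Lemma 2 applies to $Q_1$, so $A_1=1$ or $B_1=1$. Then $Q_1$ is generated by $n$ elements, and hence
$$d(Q_1)=d(Q_2)=n.$$
Lemma 2 now applies to $Q_2$ as well, so $A_2=1$ or $B_2=1$.

By (7), the element $x_1$ cannot die in both $Q_1$ and $Q_2$. Therefore $B_k=1$ for some $k$. Write $Q$ for this $Q_k$.

*Step 4: this side has group $\widehat G$.* By (2), the map $\Pi\to Q$ factors as
$$\Pi\longrightarrow\widehat G\xrightarrow{\ \kappa\ }Q.$$
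The map $\kappa$ is onto and $d(\widehat G)=n=d(Q)$, so $\kappa$ is bijective on $H^1$. It is injective on $H^2$ by (8). By (P2), $\kappa$ is an isomorphism.

By (11), $w=1$ in $\widehat G$. Since $G$ retracts onto $H$, the word $w$ dies in every finite 2-group quotient of $H$. ∎

## 6. Proofs of the theorems

*Proof of Theorem B.* By Propositions 1, 4 and 5, the computable sequence $M(w_m)$ has all the required properties except possibly hyperbolicity.

Ruberman proved that every closed orientable 3-manifold $Z$ is invertibly homology cobordant to a hyperbolic one [Ru, Theorem 2.6]. Thus there is a closed hyperbolic 3-manifold $Z^h$, smoothly embedded in the interior of $Z\times[0,1]$, that splits this product into two homology cobordisms.

Such a $Z^h$ can be found algorithmically. Enumerate the PL triangulations of $Z\times[0,1]$ by stellar moves and their inverses, and enumerate their subcomplexes. For each subcomplex, test whether it is a closed 3-manifold in the interior that splits the product into two homology cobordisms. If so, test whether it is hyperbolic, which is decidable by geometrization [Ku]. Ruberman's theorem guarantees that the search ends.

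Put $M_m=M(w_m)^h$. It has the same homology as $M(w_m)$.

If $m\in S_0$, then $M(w_m)$ has a bicollared embedding in $S^4$. The bicollar contains a locally flat copy of $M_m$.

Now suppose $M_m$ embeds in a $\mathbb Z/2$-homology 4-sphere. By [An] we may assume the embedding is locally flat. Cut along $M_m$, and insert a homology cobordism from $M_m$ to $M(w_m)$ followed by its reverse. The result is a $\mathbb Z/2$-homology 4-sphere containing $M(w_m)$. By Propositions 5 and 1, $m\notin S_1$. ∎

*Proof of Theorem A.* An embedded 3-manifold misses a point of $S^4$, so embeddability in $S^4$ and in $\mathbb R^4$ are equivalent. Suppose an algorithm decided topological or locally flat embeddability for hyperbolic manifolds with $H_1\cong\mathbb Z^{2n}$. By Theorem B, the set of $m$ for which $M_m$ embeds would be decidable, would contain $S_0$, and would miss $S_1$. This contradicts recursive inseparability. ∎
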